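\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\Diff}{\operatorname{Diff}^{\omega}(M,\mu)}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lip}{\operatorname{Lip}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Analytic weakly mixing diffeomorphisms\\ with an arbitrary non-Brjuno angle}
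\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On every closed manifold of dimension at least three with a volume preserving analytic circle action, and for every non-Brjuno number $\alpha$, we obtain analytic weakly mixing diffeomorphisms as limits of conjugates of the rotation by $\alpha$. If the action has a fixed point, the condition on $\alpha$ is also necessary.
\end{abstract}

\section{Introduction}

The approximation by conjugation (AbC) method of Anosov and Katok \cite{AK} produces ergodic diffeomorphisms out of a circle action. Two basic questions about it are on which manifolds it works, and for which angles. This paper addresses both in the analytic category.

Let $M$ be a closed connected real-analytic manifold of dimension $d$, with an analytic volume form $\mu$ of total mass one. Let $S=\{S_t\}_{t\in\T}$, $\T=\R/\Z$, be a non trivial analytic action preserving $\mu$. The maps given by the method are limits of elements of
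\[
 \mathcal A_\alpha=\{H\circ S_\alpha\circ H^{-1}\;|\;H\in\Diff\},
\]
or of the corresponding class with smooth conjugacies. In the smooth category, Fayad and Saprykina \cite{FS} found weakly mixing limits for every such action in dimension $d\geq 2$ and every Liouville number $\alpha$.

Analytic constructions have depended on special features of $M$. On $\T^2$, weakly mixing examples were obtained in \cite{FS} when $|\alpha-p/q|<\exp(-q^{1+\delta})$ has infinitely many solutions for some $\delta>0$. Further results on tori are due to Banerjee and Kunde \cite{BK}, who point to general manifolds as an open problem. On odd dimensional spheres, Fayad and Katok \cite{FK} built uniquely ergodic examples and Farr\'e \cite{Fa} built weakly mixing ones. Both works use a transitive family of entire maps commuting with the action. Berger \cite{Be1,Be2} extended the method to the cylinder, the disc and the two-sphere by deforming the complex structure, and Delaporte \cite{De1,De2} obtained ergodic examples on these surfaces in this way. In these constructions on spheres and surfaces the angle is an output of the induction. The lack of control over its arithmetic is pointed out in \cite{Fa}.

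Let $p_n/q_n$ be the convergents of an irrational number $\alpha$. Recall that $\alpha$ is a \emph{Brjuno number} if $\sum_n q_n^{-1}\log q_{n+1}<\infty$, and a \emph{non-Brjuno number} otherwise. We denote by $M_r$, $0<r\leq r_*$, the complex tube of radius $r$ around $M$ (see Section \ref{sec_prelim}). Our main result is the following.

\begin{main}\label{thmA}
Let $d\geq3$ and let $\alpha$ be any non-Brjuno number. For every $r<r_*$ and $\eps>0$ there is a weakly mixing $f\in\Diff$ which is holomorphic and $\eps$-close to $S_\alpha$ on $M_r$, and which is a uniform limit on $M_r$ of elements of $\mathcal A_\alpha$. If the action is free, $f$ can also be taken uniquely ergodic.
\end{main}

In the presence of a fixed point this determines exactly which angles occur. A fixed point always exists if the Euler characteristic of $M$ is not zero.

\begin{main}\label{thmB}
Let $d\geq3$ and assume that $S$ has a fixed point. For irrational $\alpha$ the following are equivalent:
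\begin{itemize}
\item[i)] $\alpha$ is a non-Brjuno number;
\item[ii)] the $C^\infty$ closure of $\mathcal A_\alpha$ contains an analytic weakly mixing map;
\item[iii)] the $C^\infty$ closure of $\mathcal A_\alpha$ contains an analytic topologically transitive map.
\end{itemize}
\end{main}

For odd dimensional spheres the size of the complex domain is arbitrary. As in \cite{FK,Fa}, let $|\cdot|_\Delta$ be the uniform distance between holomorphic extensions of two maps, and of their inverses, on the ball of radius $\Delta$ in $\C^{2m}$.

\begin{main}\label{thmC}
Let $S$ be the Hopf action on $\mathbb S^{2m-1}$, $m\geq2$, and let $\alpha$ be any non-Brjuno number. For all $\Delta>1$ and $\eps>0$ there is a weakly mixing and uniquely ergodic $f$ with $|f-S_\alpha|_\Delta<\eps$ which is a $|\cdot|_\Delta$-limit of elements of $\mathcal A_\alpha$.
\end{main}

\begin{remark}
The fixed point cannot be dropped from Theorem \ref{thmB}. If $S$ translates the first coordinate of $\T^d$ and $\alpha$ is irrational, the conjugates of $S_\alpha$ by $SL(d,\Z)$ are dense among all translations. Hence ii) holds there for every irrational $\alpha$. We do not know whether the condition on $\alpha$ is necessary in Theorem \ref{thmC}. We also leave open the case $d=2$ of Theorems \ref{thmA} and \ref{thmB}.
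\end{remark}

The proof draws on several earlier ideas. Accumulating the terms of the Brjuno series by successive surgeries is the idea behind Yoccoz's non-linearizable germs in one complex variable \cite{Yo}. Making a conjugacy almost trivial on a complex collar, and then regluing along that collar, follows Berger \cite{Be2}. Our twist maps are localized versions of those in \cite{FK,Fa}. We also use Grauert's method of bumps \cite{Gr} and a quantitative volume preserving version of Forstneri\v c's splitting lemma \cite{Fo}. The new ingredient is a volume preserving surgery in several variables, Lemma \ref{lem_cut}, and its use to shrink complex domains. The implication iii) $\Rightarrow$ i) is a short consequence of the linearization theorem of R\"ussmann and Raissy \cite{Ru,Ra}.

\subsection{Plan of the paper}
\begin{itemize}
\item[i)] Section \ref{sec_mix} gives a criterion for weak mixing and unique ergodicity.
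\item[ii)] Section \ref{sec_constr} introduces the twist maps and explains one step of the construction.
\item[iii)] Section \ref{sec_proof} states the inductive proposition and deduces Theorem \ref{thmA} from it.
\item[iv)] Section \ref{sec_surgery} develops the surgery.
\item[v)] Section \ref{sec_ind} proves the inductive proposition.
\item[vi)] Section \ref{sec_last} proves Theorems \ref{thmB} and \ref{thmC}.
\end{itemize}

\subsection{Preliminaries and notation}\label{sec_prelim}

Nonzero integer multiples of a non-Brjuno number are non-Brjuno, so we may assume that $S$ is effective. The points with non trivial stabilizer then form a finite union $\Sigma$ of closed submanifolds. They have codimension at least two, because $S$ preserves orientation. Thus $M\setminus\Sigma$ is connected and has full measure.

\medskip
\textbf{Complex domains:} By \cite{Gr}, $M$ embeds analytically in a Euclidean space. Taking sufficiently many Fourier components of the embedding along the orbits, we may assume that $M\subset\R^D$ and that $S$ is the restriction of an orthogonal linear action. Let $M_\C\subset\C^D$ be a small Stein complexification of $M$, on which $\mu$ extends to a holomorphic volume form. Let $\sigma$ be complex conjugation, and put
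\[
 \rho(z)=|\Im z|^2,\qquad M_r=\{z\in M_\C\;|\;\rho(z)\leq r^2\}.
\]
The function $\rho$ is strictly plurisubharmonic (psh). We fix $r_*\leq 1$ so small that $M_{r_*}$ is compact and that Lemma \ref{lem_kappa} below holds. This number depends only on $(M,\mu,S)$ and the embedding.

A set or a function is \emph{invariant} if it is invariant under $\sigma$ and all $S_t$. A point $p$ is \emph{regular} if its stabilizer is trivial and $S_tp\neq\sigma p$ for all $t\in\T$. An \emph{$\eps$-perturbation} on a $\sigma$-invariant set $K$ is a holomorphic map $F$, defined near $K$, which preserves $\mu$, commutes with $\sigma$, and satisfies $\dist(F,S_\alpha)\leq\eps$ on $K$. An analytic self-map of $M$ preserving the form $\mu$ is a covering of degree one, so it belongs to $\Diff$.

\medskip
\textbf{Arithmetic:} Until the end of Section \ref{sec_ind}, $d\geq 3$ and $\alpha$ is a fixed non-Brjuno number. We refer to the index $n$ of a convergent as a \emph{time}, and call it \emph{active} if $q_n^{-1}\log q_{n+1}\geq n^{-2}$. Put
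\[
 g_n=\begin{cases}\min\{1,\;q_n^{-1}\log q_{n+1}\}&\text{if $n$ is active,}\\0&\text{otherwise,}\end{cases}
 \qquad\quad \eps_n=\exp(-q_n^{1/3}).
\]
Besides the exponential growth of $q_n$, we only use the following facts:
\begin{equation}\label{eq_arith}
 \sum_n g_n=\infty,\qquad \frac1{2q_nq_{n+1}}\leq\Big|\alpha-\frac{p_n}{q_n}\Big|\leq\frac1{q_nq_{n+1}}.
\end{equation}

\section{Weak mixing}\label{sec_mix}

\subsection{Approximate ergodicity and mixing}

Let $\Lip(M)$ and $\Lip(M\times M)$ be the sets of $1$-Lipschitz functions with zero mean. We write $\Pi$ for the average along the action, which is taken diagonally on $M\times M$:
\[
 \Pi\Phi(p)=\int_\T\Phi(S_tp)\,dt,\qquad \Pi\Phi(p,p')=\int_\T\Phi(S_tp,S_tp')\,dt .
\]

\begin{definition}
A map $H\in\Diff$ is \emph{$\eps$-mixing} if $\|\Pi(\Phi\circ(H\times H))\|_{L^2}\leq\eps$ for all $\Phi\in\Lip(M\times M)$. It is \emph{$\eps$-ergodic} if $\sup|\Pi(\Phi\circ H)|\leq\eps$ for all $\Phi\in\Lip(M)$.
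\end{definition}

\subsection{Criterion for weak mixing}

\begin{lemma}\label{lem_crit}
Given $L,\eps>0$ there are $m\geq1$ and $\delta>0$ with the following property. Let $H$ be $L$-Lipschitz and $\eps$-mixing, let $F$ be $\delta$-close to $S_\alpha$ on $M$, and let $f=HFH^{-1}$. Then
\begin{equation}\label{eq_crit}
 \Big\|\frac1m\sum_{j<m}\Phi\circ(f\times f)^j\Big\|_{L^2}\leq2\eps\qquad\text{for all }\Phi\in\Lip(M\times M).
\end{equation}
If $H$ is also $\eps$-ergodic, then
\begin{equation}\label{eq_crit2}
 \sup\Big|\frac1m\sum_{j<m}\Phi\circ f^j\Big|\leq2\eps\qquad\text{for all }\Phi\in\Lip(M).
\end{equation}
Moreover, let $f\in\Diff$. If for every $\eps$ it satisfies \eqref{eq_crit} with some $m$, it is weakly mixing. If the same holds for \eqref{eq_crit2}, it is uniquely ergodic.
\end{lemma}

\begin{proof}
Since $\alpha$ is irrational, Birkhoff averages of $S_\alpha$ and of $S_\alpha\times S_\alpha$ converge to $\Pi$, uniformly in the point and in the $L$-Lipschitz function. This gives $m$, and then $\delta$ is given by continuity. Next, \eqref{eq_crit} bounds by $2\eps$ the projection of $\Phi$ on the $(f\times f)$-invariant functions. If this holds for all $\eps$, then $f\times f$ is ergodic. Likewise \eqref{eq_crit2} bounds the integral of $\Phi$ against any $f$-invariant probability measure.
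\end{proof}

\section{Construction of the map}\label{sec_constr}

Consider the model space $(\C/\Z)^2\times\C^{d-2}$, with coordinates $(\theta,\varphi,x)$, the action $\theta\mapsto\theta+t$ and the standard volume form. Put
\[
 \varrho=|\Im\theta|^2+|\Im\varphi|^2+|x|^2 .
\]

\begin{definition}
A \emph{toral chart} in $M_r$ is a holomorphic embedding $\iota$ into $M_r$ of a neighbourhood of $\{\varrho\leq2b^2\}$, for some $0<b<1$, which commutes with $\sigma$ and with the actions, and which preserves volume up to a constant factor.
\end{definition}

We use $(\theta,\varphi,x)$ as coordinates on the image of $\iota$, and we let $O_\iota\subset M$ be the set of its real points with $|x|<b/4$.

\begin{lemma}\label{lem_charts}
For every $r$ and $p\in M\setminus\Sigma$ there are $d$ toral charts $\iota$ in $M_r$ with $p\in O_\iota$, whose fields $\partial_\varphi$ form a basis of $T_pM$.
\end{lemma}

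\begin{proof}
Near the orbit of $p$ take equivariant analytic coordinates $(\theta,w)\in\T\times\R^{d-1}$ centred at $p$. After integrating the density of $\mu$ in $w_1$, this density is constant. By an equivariant linear change of coordinates, any vector transverse to the orbit can be made equal to $\partial_{w_2}$. Take polar coordinates $(R,2\pi\varphi)$ in the $(w_1,w_2)$-plane around a nearby point $(-c,0)$. Put $x=(R^2-c^2,w_3,\dots,w_{d-1})$ and choose $b$ small.
\end{proof}

Given a toral chart, an integer $q$ and $T>0$, the \emph{twist} is the entire volume preserving map of the model space
\begin{equation}\label{eq_twist}
 h(\theta,\varphi,x)=\big(\theta,\;\varphi+A(x)\cos2\pi q\theta,\;x\big),\qquad A(x)=\exp\Big(T\big(\tfrac{b^2}{16}-\textstyle\sum_j x_j^2\big)\Big).
\end{equation}
Let $h_{q,T}:M\to M$ be equal to $h$ on $\{|x|\leq b/2\}$ and to the identity elsewhere, where we also put $A=0$. Let $R_s$ be the translation of $\varphi$ by $s$. Let $\cP_\iota$ be the orthogonal projection of $L^2(M)$ which averages a function along $\{R_s\}_{s\in\T}$ on $O_\iota$ and leaves it unchanged outside $O_\iota$.

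\begin{lemma}\label{lem_twist}
As $q,T\to\infty$, uniformly for $\Phi$ in a compact set of continuous functions,
\begin{align}
 &\sup_p\Big|\Pi(\Phi\circ h_{q,T})(p)-\int_0^1\Pi\Phi(R_{A(p)\cos2\pi v}\,p)\,dv\Big|\to0,\label{eq_av1}\\
 &\big\|\Pi(\Phi\circ(h_{q,T}\times h_{q,T}))-(\cP_\iota\otimes\cP_\iota)\Pi\Phi\big\|_{L^2}\to0.\label{eq_av2}
\end{align}
\end{lemma}

\begin{proof}
In the integral defining $\Pi$ write $t=(j+v)/q$. The displacement of $\varphi$ does not depend on $j$, so the sum over $j$ is a Riemann sum for $\Pi\Phi$. This proves \eqref{eq_av1}. It also shows that the first term in \eqref{eq_av2} is uniformly close to
\[
 \int_0^1\Pi\Phi\big(R_{A(p)\cos2\pi(q\theta+v)}\,p,\;R_{A(p')\cos2\pi(q\theta'+v)}\,p'\big)\,dv .
\]
We have $A\to\infty$ on $O_\iota$ and $A\to0$ off its closure. For almost every $(p,p')\in O_\iota\times O_\iota$ the ratio $A(p)/A(p')$ tends to $0$ or to $\infty$. Every nonzero integer combination of the two displacements is then a sinusoid in $v$ whose amplitude $a$ tends to infinity. Since $\int_0^1e^{2\pi ia\cos2\pi v}dv\to0$, Weyl's criterion shows that the pair of displacements equidistributes in $\T^2$. If only one of the points is in $O_\iota$, its displacement equidistributes in $\T$ for the same reason. Dominated convergence gives \eqref{eq_av2}. The convergence is uniform on compact sets because all the operators involved are contractions.
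\end{proof}

\subsection{Plan for one step of the construction}
\begin{itemize}
\item[1)] Take $q=q_n$ and $T$ comparable to $q\eta$. On a complex domain of width $\eta$ the twist has size $e^{Cq\eta}$, and its commutator with $S_\alpha$ is smaller by a factor $q_{n+1}$. So the twist can be used if $C\eta<g_n$. The difficulty is that $g_n$ may tend to zero, whereas the limit map must be holomorphic on a fixed domain.
\item[2)] We show that any small perturbation on a thin domain is conjugate to a small perturbation on the fixed domain. At each time $n$, a shear of frequency $q_n$ makes the orbits in a layer of depth comparable to $g_n$ leave the domain. Where all orbits leave, every small perturbation is conjugate to the unperturbed map, so the perturbation need not be defined there. Since $\sum g_n=\infty$, the width near the chart eventually drops below $g_n/C$.
\item[3)] At that time we insert the twist. It stretches the domain enormously in the direction of $\Im\varphi$, and we use later times to cut the stretched domain back.
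\end{itemize}

\section{Proof of Theorem \ref{thmA}}\label{sec_proof}

\begin{proposition}[Inductive step]\label{prop_ind}
Let $0<r<r'<r_*$ and $\eps>0$, and fix a toral chart in $M_r$. There are $q,T>1/\eps$ and $\delta,L>0$ with the following property. For every $\delta$-perturbation $F$ on $M_{r'}$ there is $G\in\Diff$ such that
\begin{itemize}
\item[i)] $GFG^{-1}$ extends to an $\eps$-perturbation on $M_r$,
\item[ii)] $G$ is $L$-Lipschitz and $\dist(G,h_{q,T})\leq\eps$ on $M$.
\end{itemize}
\end{proposition}

The proof is given in Section \ref{sec_ind}. We first combine finitely many such steps.

\begin{lemma}\label{lem_block}
Let $0<r<r'<r_*$ and $\eps>0$. There are $\delta,L>0$ such that for every $\delta$-perturbation $F$ on $M_{r'}$ there is an $L$-Lipschitz and $\eps$-mixing $G\in\Diff$ for which $GFG^{-1}$ extends to an $\eps$-perturbation on $M_r$. If $S$ is free, $G$ can also be taken $\eps$-ergodic.
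\end{lemma}

\begin{proof}
Consider a list of toral charts $\iota_1,\dots,\iota_k$ in $M_r$ and radii $r=r_0<\dots<r_k=r'$. For $j=1,\dots,k$ in turn, apply Proposition \ref{prop_ind} to $\iota_j$ and $r_{j-1}<r_j$, with a tolerance smaller than the $\delta$ of the preceding step. Starting from $F$ and going back through the steps gives a conjugacy $G=G_1\cdots G_k$.

For a test function $\Phi$ let $u_j=\Pi(\Phi\circ G_1\cdots G_j)$, the maps acting diagonally in the case of $M\times M$. A Lipschitz bound for $G_1\cdots G_{j-1}$ is known before the $j$th tolerance is chosen. So by Lemma \ref{lem_twist} we can arrange that $u_j$ is obtained from $u_{j-1}$ by the operators in \eqref{eq_av1} and \eqref{eq_av2}, up to errors that are as small as we wish, uniformly in $\Phi$ and $F$. We omit these errors from now on. It remains to choose the list.

By Lemma \ref{lem_charts} there are countably many charts such that any function fixed by all their projections is locally constant on $M\setminus\Sigma$, and hence constant. Halperin's theorem \cite{Ha} states that the powers of a finite product of orthogonal projections converge strongly to the projection on the intersection of their ranges. So the projection on the constants is a strong limit of products $\cP_{\iota_k}\cdots\cP_{\iota_1}$, and the same is true of the tensor squares. Strong convergence is uniform on compact sets. Hence a suitable list makes $\|u_k\|_{L^2}$ arbitrarily small for all test functions. This smallness persists when the list is prolonged.

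Now let $S$ be free. Cover $M$ by finitely many small balls $B$, each equipped with the $d$ charts given by Lemma \ref{lem_charts} at its centre. Append all these charts to the list, the $d$ charts of each ball consecutively. Let $\Phi\in\Lip(M)$ and $m=\sup|u_k|$, and consider the nonnegative functions $v_j=m\pm u_j$ for $j\geq k$. The operator in \eqref{eq_av1} is a Markov operator preserving $\mu$, and it has two further properties.

First, it converges uniformly to $\cP_\iota$ on compact subsets of $O_\iota$. For $p$ in the doubled ball $2B$, the map $(s_1,\dots,s_d)\mapsto R^1_{s_1}\cdots R^d_{s_d}p$ formed with the charts of $B$ is a diffeomorphism on a fixed small cube. So just after these $d$ steps,
\[
 v_j\geq c\,m-C\|u_k\|_{L^1}\quad\text{on }2B,
\]
where $c,C>0$ depend only on the appended charts. Second, for each $e>0$ the set of $v\in[0,1]$ with $\dist(A\cos2\pi v,\Z)\leq e$ has measure bounded below, uniformly in $A\geq0$. So each later step retains a fixed fraction of this lower bound, on a slightly smaller ball.

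At the end the lower bound holds on all of $M$, with other constants. Therefore $\sup|u|\leq(1-c)m+C\|u_k\|_{L^1}$. We make $\|u_k\|_{L^2}$ sufficiently small and append this group of charts sufficiently many times. Then $G$ is $\eps$-ergodic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Fix radii $r<r_1<r_2<\dots<r_*$. For $k=1,2,\dots$ apply Lemma \ref{lem_block} to $r_k<r_{k+1}$ with a tolerance $e_k$, obtaining $\delta_k$ and $L_k$. We take $e_1=\min\{\eps,1\}$. We take $e_{k+1}$ smaller than $\delta_k$, than $1/((k+1)L_1\cdots L_k)$, and than the $\delta$ given by Lemma \ref{lem_crit} for $(L_1\cdots L_k,1/k)$. Let $m_k$ be the corresponding $m$.

For each $j$ put $F_{j+1}=S_\alpha$ and define $F_k=G_kF_{k+1}G_k^{-1}$ for $k=j,\dots,1$. Then $f_j:=F_1$ belongs to $\mathcal A_\alpha$ and is an $\eps$-perturbation on $M_{r_1}$. For $k\leq j$ the map $G_1\cdots G_k$ is $1/k$-mixing, so $f_j$ satisfies \eqref{eq_crit} with $m_k$ and $1/k$. In the free case it also satisfies \eqref{eq_crit2}. By Montel's theorem a subsequence of $\{f_j\}$ converges uniformly near $M_r$. The inequalities pass to the limit, and Lemma \ref{lem_crit} applies.
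\end{proof}

\section{Surgery on complex domains}\label{sec_surgery}

In this section we work in a fixed compact part of either $M_\C$ or the model space. The letter $P$ denotes a sufficiently large parameter. The letter $N$ denotes fixed exponents, which may change from line to line. An exponent in a smallness hypothesis is always taken much larger than those in the conclusion.

\subsection{Deformations and gluing}

A \emph{deformation} on an open set $E$ is an integrable family $\omega=\{\omega_s\}_{s\in[0,1]}$ of bounded holomorphic $(d-2)$-forms. Its \emph{size} is $|\omega|=\int\sup_E|\omega_s|\,ds$ and its \emph{integral} is $\hat\omega=\int\omega_s\,ds$. Its \emph{flow} is the time one map of the vector field $X_s$ defined by $i_{X_s}\mu=d\omega_s$. It is \emph{real} if $\sigma^*\omega_s=\overline{\omega_s}$.

Flows preserve $\mu$, and real ones commute with $\sigma$. If $|\omega|\leq P^{-N}$, Cauchy's estimates show that the flow is defined, and is $P^N|\omega|$-close to the identity in $C^2$, at distance $1/P$ from the complement of $E$. Composition of flows corresponds to concatenation of deformations, under which sizes and integrals add. Inversion changes the sign of the integral.

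\begin{lemma}\label{lem_quad}
If $\hat\omega=0$ and $|\omega|\leq P^{-N}$, then at distance $1/P$ from the complement of $E$ the flow of $\omega$ is also the flow of a deformation of size at most $P^N|\omega|^2$. This deformation is real if $\omega$ is.
\end{lemma}

\begin{proof}
Let $\phi_s$ be the isotopy generated by $\omega$. Let $\chi_s^t$ be the time $t$ map of the autonomous field given by $\int_0^s\omega_u\,du$. The isotopy $s\mapsto\chi^1_s$ starts and ends at the identity. It is generated by $\tilde\omega_s=\int_0^1(\chi_s^t)_*\omega_s\,dt$, and $|\tilde\omega_s-\omega_s|\leq P^N|\omega|\sup|\omega_s|$. So $(\chi_s^1)^{-1}\phi_s$ has the same end point as $\phi_s$, and it is generated by $(\chi^1_s)^*(\omega_s-\tilde\omega_s)$.
\end{proof}

We will use this lemma twice, in the following \emph{quadratic iteration}. Let $c_k$ be the flow of a deformation $\omega_k$ on $E_k$. Suppose that, after shrinking $E_k$ by a margin of order $2^{-k}/P$, we can compose $c_k$ with flows of deformations of size at most $(2^kP)^N|\omega_k|$ so that the total integral vanishes. By Lemma \ref{lem_quad}, the result $c_{k+1}$ is the flow of some $\omega_{k+1}$ with $|\omega_{k+1}|\leq(2^kP)^{N}|\omega_k|^2$. If $|\omega_0|\leq P^{-N}$, it follows that $c_k$ tends to the identity and that the corrections have total size at most $P^N|\omega_0|$.

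\begin{lemma}\label{lem_pot}
Let $E=\{\zeta\in\C/\Z\;|\;|\Im\zeta|<a\}\times Y$, where $Y\subset\C^{d-1}$ is open and convex, with diameter at most $P$. Let $c$ be holomorphic, volume preserving and $\eps$-close to the identity on $E$, with $\eps\leq P^{-N}$. Then, at distance $1/P$ from the complement of $E$, $c$ is the flow of a deformation of size at most $P^N\eps$.
\end{lemma}

\begin{proof}
The radial contraction of $Y$ provides a primitive for every closed holomorphic form of degree at least two, linearly and with a polynomial bound. Let $c_s=\mathrm{id}+s(c-\mathrm{id})$. Then $c_s^*\mu=\mu+d\gamma_s$ with $\gamma_0=\gamma_1=0$. Moser's method gives maps $m_s$ with $m_s^*c_s^*\mu=\mu$ and $m_0=m_1=\mathrm{id}$. The isotopy $c_sm_s$ joins the identity to $c$. It is generated by divergence free fields $X_s$, which are bounded by $P^N\eps$ by Cauchy's estimates. Since $d-1\geq2$, the closed forms $i_{X_s}\mu$ have primitives with the required bound.
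\end{proof}

\begin{lemma}[Gluing]\label{lem_glue}
Let $\delta\geq1/P$ and $\eps\leq P^{-N}$. Let $\psi$ be an invariant psh function with $\{\psi\leq\delta\}$ compact. Let $\vartheta$ be a $\sigma$-invariant function on $\{\psi<\delta\}$ with $|\vartheta\circ S_\alpha-\vartheta|\leq\eps$. Assume that both functions are locally $P$-Lipschitz, and put
\[
 U_t=\{\psi<t,\ \vartheta<t\},\qquad V_t=\{\psi<t,\ \vartheta>-t\}.
\]
Let $F_U$ and $F_V$ be $\eps$-perturbations on $U_\delta$ and $V_\delta$. Let $c$ be the flow of a real deformation of size at most $\eps$ on $U_\delta\cap V_\delta$, with $cF_U=F_Vc$ on $U_{\delta/2}\cap V_{\delta/2}$.

Then there are real deformations of size at most $P^N\eps$ on $U_{\delta/2}$ and $V_{\delta/2}$, whose flows $G_U,G_V$ satisfy $G_U=G_V\,c$ on $U_{\delta/4}\cap V_{\delta/4}$. The formulas
\[
 f=G_UF_UG_U^{-1}\ \text{ on }U_{\delta/8},\qquad f=G_VF_VG_V^{-1}\ \text{ on }V_{\delta/8}
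\]
define a $P^N\eps$-perturbation on $\{\psi\leq0\}$.
\end{lemma}

\begin{proof}
Let $\omega$ be a real deformation on $U_t\cap V_t$, where $\delta/2<t\leq\delta$. Let $\chi$ be a cut-off function of $\vartheta$, equal to $0$ for $\vartheta\leq-\delta/4$ and to $1$ for $\vartheta\geq\delta/4$. Extended by zero, $\bar\partial\chi\wedge\hat\omega$ is a bounded $\bar\partial$-closed form on the pseudoconvex set $\{\psi<t\}$.

By H\"ormander's theorem for vector bundles \cite[Ch.~VIII]{Dem}, the equation $\bar\partial u=\bar\partial\chi\wedge\hat\omega$ has a solution with an $L^2$ estimate. The constant is uniform over the pseudoconvex open subsets of a fixed compact part of a Stein manifold. By symmetrizing we may take $u$ real. The forms
\[
 \omega^U=\chi\hat\omega-u,\qquad\omega^V=(\chi-1)\hat\omega-u
\]
are holomorphic on $U_t$ and $V_t$, and $\omega^U-\omega^V=\hat\omega$. By the mean value inequality they are bounded by $(P/e)^N|\omega|$ on $U_{t-e}$ and $V_{t-e}$.

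Compose the flow of $\omega$ on the left with the flow of $\omega^V$, and on the right with the inverse of the flow of $\omega^U$. The total integral vanishes, so the quadratic iteration applies. It produces $G_U$ and $G_V$ with $G_V\,c\,G_U^{-1}=\mathrm{id}$. All the maps involved change $\psi$ and $\vartheta$ by much less than $\delta$. Hence the two formulas for $f$ agree on the overlap.
\end{proof}

\subsection{Removing caps}

Fix a compact invariant set, called the \emph{core}. In $M_\C$ the core is always $M$. The domains considered below contain a neighbourhood of it.

\begin{definition}[Domination]
An invariant set $K'$ \emph{dominates} an invariant set $K$ \emph{at time $n$} if the following holds. For every $\eps_{n+1}$-perturbation $F$ on $K'$ there are an $\eps_n$-perturbation $f$ on $K$, and a real deformation of size at most $\eps_n$ on the $1/q_n$-neighbourhood of the core, whose flow $G$ satisfies $fG=GF$ on the core.

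We say that $K'$ dominates $K$ \emph{between times $i$ and $k$} if there are sets $K=K_i,\dots,K_k=K'$ such that $K_{n+1}$ dominates $K_n$ at time $n$ for $i\leq n<k$.
\end{definition}

If $K\subset K'$ the condition holds trivially, so we can always enlarge a domain or let time pass. Domination between times $i$ and $k$ turns an $\eps_k$-perturbation into an $\eps_i$-perturbation. The conjugacy is the composition of the successive flows. If the core is $M$, it belongs to $\Diff$, and its $C^1$ distance to the identity tends to zero as $i\to\infty$. If the core has interior and $i$ is large, then on any given compact subset of that interior the conjugacy is the flow of a real deformation of size at most $\sum_{n\geq i}\eps_n$.

\begin{definition}
An \emph{$L$-system of caps} is a pair $(\psi,\cC)$ with the following properties.
\begin{itemize}
\item[(C1)] $\cC$ is an $S$-invariant open set with finitely many components, and $\cC\cap\sigma\cC=\emptyset$. Each component has holomorphic coordinates $(\zeta,x)\in\C/\Z\times\C^{d-1}$ in which $S_t$ is $\zeta\mapsto\zeta\pm t$ and $\mu$ has constant density. These coordinates distort lengths by a factor at most $L$. In them the component is convex, lies in $\{|x|\leq L\}$, and is mapped into itself by the projection $\pi$ which sets $x_1=0$. We put $\ell=-\Im\zeta$.
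\item[(C2)] $\psi\geq0$ is an invariant psh function on an open set containing $\cC$, and $\{\psi\leq1/L\}$ is compact. It is locally $L$-Lipschitz. In the above coordinates it is convex and $L$-Lipschitz.
\item[(C3)] On $\cC\cap\{\ell\geq-1/L\}$ we have $\psi\circ\pi\leq\psi$. The points of this set with $\psi\leq1/L$ are at distance at least $1/L$ from the complement of $\cC$.
\item[(C4)] The $1/L$-neighbourhood of the core lies in $\{\psi=0\}\setminus(\cC\cup\sigma\cC)$.
\end{itemize}
\end{definition}

Extend $\ell$ to $\sigma\cC$ by symmetry and by $-\infty$ elsewhere, and put $K(\beta,t)=\{\ell\leq\beta,\ \psi\leq t\}$.

\begin{lemma}[Cutting]\label{lem_cut}
Let $n$ be a sufficiently large active time, and let $\delta=q_n^{-1/2}$. Let $(\psi,\cC)$ be an $L$-system of caps with $L\leq q_n^{1/10}$. If $\beta,t\geq0$ and $t+10\delta\leq1/L$, then $K(\beta,t+10\delta)$ dominates $K(\beta+g_n/100,t)$ at time $n$.
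\end{lemma}

\begin{proof}
Write $q=q_n$ and $Q=q_{n+1}$, so that $Q\geq e^{q/n^2}$. Let $F$ be an $\eps_{n+1}$-perturbation on $K(\beta,t+10\delta)$. Put
\[
 \psi_1=\max\{0,\ \psi-t,\ \ell-\beta-g_n/100\}.
\]
By (C3) this function is psh on $\{\psi<1/L\}$, and it inherits the convexity of $\psi$ and the inequality in (C3). We must construct $f$ on $\{\psi_1=0\}$. We describe the construction on one component of $\cC$. It is carried out on all components, and on $\sigma\cC$ by symmetry. We assume that $S_t$ is $\zeta\mapsto\zeta+t$, the other sign being identical.

\medskip
\textbf{Step 1: the shear.} Translate $\zeta$ so that $\ell_1:=-\Im\zeta=\ell-\beta+\delta$. Then $F$ is defined on $\{\psi_1\leq10\delta,\ \ell_1\leq\delta\}$. Put
\[
 z=e^{2\pi iq\zeta},\qquad B(\zeta,y)=(\zeta,\,y_1+z,\,y_2,\dots,y_{d-1}).
\]
The shear $B$ commutes with $S_{1/q}$. It is the flow of a constant multiple of the form $z\,dx_2\wedge\dots\wedge dx_{d-1}$. On $D=\{\psi_1<\delta\}$ we have $\ell_1\leq g_n/50$, hence $|z|=e^{2\pi q\ell_1}\leq Q^{1/2}$. By \eqref{eq_arith},
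\begin{equation}\label{eq_shear}
 \dist(BS_\alpha B^{-1},S_\alpha)\leq Q^{-1/3}\quad\text{on }D\cap\cC .
\end{equation}

\textbf{Step 2: the pieces.} On $D\cap\{\ell_1\geq-3\delta\}$ let $\psi_2=\min\{\psi_1\circ B^{-1},5\delta\}$, with the value $5\delta$ when $B^{-1}$ takes the point out of the chart. Where $\psi_2<5\delta$ we have $|z|\leq2L$, and in particular $\ell_1<\delta/2$. Together with (C3), this shows that $\psi_2$ is locally $q^3$-Lipschitz. Define
\[
 \vartheta=\max\big\{-\delta,\ \min\{\ell_1+2\delta,\ 3\delta-\psi_2\}\big\}
\]
on this set, and $\vartheta=-\delta$ on the rest of $D$. This function is $S_{1/q}$-invariant, so $|\vartheta\circ S_\alpha-\vartheta|\leq Q^{-1/2}$.

For $-3\delta\leq\ell_1\leq-\delta/2$ we have $|z|\leq e^{-\pi\sqrt q}$, hence $\psi_2<2\delta$. Therefore the set $U_\delta$ of Lemma \ref{lem_glue}, formed with $\psi_1$ and $\vartheta$, is the disjoint union of
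\[
 U^-=D\cap\{\ell_1<-\delta\}\qquad\text{and}\qquad U^+=D\cap\{\psi_2>2\delta\}.
\]
Here $U^-$ includes the part of $D$ outside the caps. The other set is $V_\delta=D\cap\{\ell_1>-3\delta,\ \psi_2<4\delta\}$, and $B^{-1}(V_\delta)$ lies in the domain of $F$. We put
\[
 F_U=F\ \text{ on }U^-,\qquad F_V=BFB^{-1}\ \text{ on }V_\delta,\qquad F_U=BS_\alpha B^{-1}\ \text{ on }U^+ .
\]
By \eqref{eq_shear}, these are $e^{-\sqrt q}$-perturbations. On $U^-\cap V_\delta$ they are conjugated by $c=B$, which is there the flow of a deformation of size at most $e^{-\sqrt q}$. It remains to define $c$ on $U^+\cap V_\delta$.

\medskip
\textbf{Step 3: the second overlap contains no full orbit.} Let $(\zeta,x)=B(\zeta,y)$ be a point of $U^+\cap V_\delta$. By convexity and the inequality $\psi_1\circ\pi\leq\psi_1$, we have $\psi_1<\delta$ on the segment joining $(\zeta,x)$ to its projection. On the other hand, $\psi_1(\zeta,y)>2\delta$. So $y_1$ is at distance at least $\delta/L$ from the segment $[0,x_1]\subset\C$, whose length is at most $L$. Consider
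\[
 w:=-\frac{z}{y_1}=\frac{y_1-x_1}{y_1}.
\]
Its argument is the angle under which that segment is seen from $y_1$. It follows that
\[
 |y_1|\geq\delta/L,\qquad q^{-1}\leq|w|\leq q,\qquad|\arg w|\leq\pi-q^{-1}.
\]
Define
\[
 E=\Big\{(\zeta,y)\;\Big|\;\psi_1(0,y)<5\delta,\ \ |y_1|>q^{-1},\ \ q^{-2}<|w|<q^2,\ \ |\arg w|<\pi-\tfrac1{2q}\Big\}.
\]
The bounds on $y_1$ and $w$ force $|\ell_1|\leq q^{-1}\log q$, which is much smaller than $\delta/L$. Hence $E$ contains the $q^{-4}$-neighbourhood of $B^{-1}(U^+\cap V_\delta)$. For the same reason, $E$ lies at distance at least $q^{-1}$ from the complement of
\[
 \{|\Im\zeta|<q^{-3/4}\}\times\{y\;|\;\psi_1(0,y)<6\delta\},
\]
and $F$ is defined on this product. By Lemma \ref{lem_pot}, $FS_\alpha^{-1}$ is on $E$ the flow of a deformation of size at most $q^N\eps_{n+1}$.

\medskip
\textbf{Step 4: linearization on $E$.} For fixed $y$, the fibre of $E$ consists of $q$ congruent rectangles in the $\zeta$-cylinder. They are permuted by $S_{1/q}$, and their centres depend holomorphically on $y$, locally. Label them by $j\in\Z/q\Z$, and let $\xi$ be the coordinate measured from the centre. Then $S_\alpha$ reads
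\[
 (j,\xi)\mapsto(j+p_n,\ \xi+\alpha'),\qquad\alpha'=\alpha-p_n/q,
\]
and $|\alpha'|$ is much smaller than the gaps between the rectangles. We let this formula act on the abstract disjoint union of the $q$ horizontal strips which prolong the rectangles. Suppose that $\alpha'>0$; otherwise exchange left and right below.

Let $v$ be bounded and holomorphic on $E$. Represent $v$ on each rectangle by Cauchy's formula with the kernel $e^{-(\xi-s)^2}/(s-\xi)$. Let $v^+$ be the contribution of the left side, and $v^-$ that of the three other sides. Then $v^+$ extends to the right along the strip and $v^-$ extends to the left, both with Gaussian decay. So the function
\[
 u=\sum_{k\geq0}v^-\circ S_\alpha^{-k}-\sum_{k\geq1}v^+\circ S_\alpha^{k}
\]
solves $u-u\circ S_\alpha^{-1}=v$. It is holomorphic in $(\zeta,y)$, and it does not depend on the labelling. If $E'$ is obtained by shrinking the rectangles by $e$, then $u$ is defined on $E'\cup S_\alpha^{-1}E'$. By \eqref{eq_arith} it is bounded there by $CqQ\,e^{-1}\sup|v|$.

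Apply this to the coefficients of $\hat\omega$, where $FS_\alpha^{-1}$ is the flow of $\omega$. We obtain a form $u$ with $u-(S_\alpha)_*u=\hat\omega$. If $\phi$ is the flow of $u$, then
\[
 (\phi^{-1}F\phi)\,S_\alpha^{-1}=\phi^{-1}\circ(FS_\alpha^{-1})\circ(S_\alpha\phi S_\alpha^{-1})
\]
is the flow of a deformation with zero integral. The quadratic iteration therefore applies, with $P=Q^2$, on a decreasing sequence of sets of the same form as $E$. It gives a map $c_0$ with $c_0S_\alpha=Fc_0$ near $B^{-1}(U^+\cap V_\delta)$. This map is the flow of a deformation of size at most $Q^N\eps_{n+1}=Q^N\exp(-Q^{1/3})$.

On $U^+\cap V_\delta$ we put $c=Bc_0B^{-1}$. Since $|z|\leq2L$ there, $c$ is the flow of a deformation of size at most $e^{-\sqrt q}$. Now apply Lemma \ref{lem_glue} with $P=q^4$ and $\eps=e^{-\sqrt q}$. We have $q^Ne^{-\sqrt q}\leq\eps_n$, so by (C4) the maps $f$ and $G=G_U$ are as required.
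\end{proof}

\subsection{Shrinking a strictly pseudoconvex domain}

We now remove many small caps at once. It is essential that the cost \eqref{eq_cost} is proportional to the scale $\eta$.

\begin{lemma}\label{lem_bump}
Fix $\Lambda\geq1$ and a compact set $\mathcal K$ of points with trivial stabilizer. There is $C$ such that the following holds for every small $s>0$ and every $i$ large enough in terms of $s$.

Let $i^{-3}\leq\eta\leq1$. Let $\psi$ be a smooth invariant function whose domain contains the $1/\Lambda$-neighbourhood of $\{\psi\leq1/\Lambda\}$, this set being compact. Assume that its $C^3$ norm is at most $\Lambda$, that its Levi form is at least $1/\Lambda$, and that $\psi\leq-\eta^2/\Lambda$ within distance $\eta/\Lambda$ of the core. Let $Z$ be an invariant set such that every point $p$ of $\Gamma=Z\cap\{|\psi|\leq s^3\eta^2\}$ satisfies
\[
 p\in\mathcal K,\qquad|d\psi(p)|\geq\eta/\Lambda,\qquad\min_{t\in\T}\dist(S_tp,\sigma p)\geq\eta/\Lambda .
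\]
Then $\{\psi+s^3\eta^2\mathbf 1_Z\leq Cs^4\eta^2\}$ dominates $\{\psi\leq0\}$ between time $i$ and a time $k$ with
\begin{equation}\label{eq_cost}
 \sum_{i\leq n<k}\min\{g_n,\eta\}\leq C\eta .
\end{equation}
\end{lemma}

\begin{proof}
Put $\xi=s\eta$. All constants are independent of $s$, $\eta$ and $i$.

\medskip
\textbf{Step 1: coordinates.} Near the orbit of $p\in\Gamma$ take equivariant holomorphic coordinates $(\theta,x)\in\C/\Z\times\C^{d-1}$, centred at $p$ and with uniform bounds. Then $\psi$ is a function of $v=-\Im\theta$ and $x$. By adding a linear function of $x$ to $\theta$ we remove the mixed quadratic terms. After a linear change of $x$, Taylor's formula reads
\[
 \psi=\psi(p)+\lambda v+\nu\Re x_2+\Re J(x)+av^2+|x|^2+O(|(v,x)|^3).
\]
Here $J$ is a holomorphic quadratic form, $a$ is positive and of order one, $\nu\geq0$, and $|\lambda|+\nu\geq c\eta$. We have used $d\geq3$ to keep $x_1$ out of the linear part.

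If $|\lambda|\geq\nu$ we absorb $J$ by replacing $\theta$ with $\theta-iJ/\lambda$. Otherwise we replace $x_2$ with $x_2+J/\nu$. Finally, we make the density of $\mu$ constant by replacing $x_1$ with the integral in $x_1$ of the normalized density. Writing $\|\cdot\|^2=av^2+|x|^2$, we obtain on $\|\cdot\|\leq c\eta$
\begin{equation}\label{eq_nf}
 \psi=\psi(p)+\lambda v+\nu\Re x_2+\|\cdot\|^2+\mathcal R,\qquad|\nabla^j\mathcal R|\leq C\|\cdot\|^{3-j}/\eta\quad(j\leq2).
\end{equation}
Choose $\lambda'$ with $|\lambda'-\lambda|\leq\xi\leq|\lambda'|$, and put $l=\lambda'v+\nu\Re x_2$. Let $\cC_p=\{\|\cdot\|<\Lambda_1\xi\}$, where $\Lambda_1$ is a large constant chosen below. For small $s$ the sets $\cC_p$ and $\sigma\cC_p$ are disjoint. Let $\chi_p\geq0$ be a standard bump function, equal to $1$ for $\|\cdot\|\leq\xi$ and to $0$ for $\|\cdot\|\geq2\xi$.

\medskip
\textbf{Step 2: bumps.} Choose a maximal family of points $p\in\Gamma$ whose orbits under $S$ and $\sigma$ are $c\xi$-separated. The sets $\{\chi_p=1\}$ and their mirror images cover $\Gamma$. Divide the family into $n_0$ classes, so that within each class the sets $\cC_p$ and $\sigma\cC_p$ are all disjoint. By a volume count, $n_0$ is bounded in terms of $\Lambda_1$. Put
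\[
 \psi_j=\psi+s\xi^2\sum(\chi_p+\chi_p\circ\sigma),
\]
where the sum runs over the first $j$ classes. The function $\psi_j-\psi$ is $O(s\xi^2)$, its gradient is $O(s\xi)$ and its Hessian is $O(s)$. So for small $s$ the function $\psi_j$ is psh, and it is uniformly convex in $(v,x)$ on each $\cC_p$. By \eqref{eq_nf}, its derivative in $x_1$ is $O(s\xi)$ on $\{x_1=0\}$. Uniform convexity now gives
\begin{equation}\label{eq_slack}
 \psi_j\circ\pi\leq\psi_j+m\quad\text{on }\cC_p,\qquad m:=Cs^2\xi^2 .
\end{equation}
For small $s$ we also have on $\cC_p$, with $C_2$ independent of $\Lambda_1$,
\begin{equation}\label{eq_sandwich}
 l+\tfrac12\|\cdot\|^2-C_2\xi^2\leq\psi_j\leq l+2\|\cdot\|^2+C_2\xi^2 .
\end{equation}
Put $\Lambda_2=C_2+9$. By \eqref{eq_sandwich}, we can fix $\Lambda_1$ so that the inequalities $\psi_j\leq\xi^2$ and $l\geq-3\Lambda_2\xi^2$ imply $\|\cdot\|\leq\Lambda_1\xi/2$.

\medskip
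\textbf{Step 3: removing one class.} We claim that, for $0\leq t\leq\xi^2/2$, the set $\{\psi_{j+1}\leq t+Cm\}$ dominates $\{\psi_j\leq t\}$. Let $\cC$ be the union of the $\cC_p$ of class $j+1$. On each of them define
\[
 \tilde\psi=\max\Big\{\psi_j,\ \psi_j\circ\pi+m\Big(2+\frac{l}{\Lambda_2\xi^2}\Big)\Big\},\qquad
 \zeta=\operatorname{sign}(\lambda')\,\theta-i\,\frac{\nu x_2+\Lambda_2\xi^2}{|\lambda'|},
\]
so that $\ell=(l+\Lambda_2\xi^2)/|\lambda'|$. The function $\tilde\psi$ is convex, and $\tilde\psi\circ\pi\leq\tilde\psi$ where $l\geq-2\Lambda_2\xi^2$. By \eqref{eq_slack} it equals $\psi_j$ where $l\leq-3\Lambda_2\xi^2$. Extend it to $\sigma\cC$ by symmetry, and to the rest of $\{\psi_j<\xi^2\}$ by $\psi_j$. By the choice of $\Lambda_1$, the extension is psh.

On $\cC\cap\{\psi_j<\xi^2\}$ we have $l\leq C\xi^2$. Hence $\ell\leq C\xi$ and $\psi_j\leq\tilde\psi\leq\psi_j+C_3m$ there. It follows that
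\[
 \big(\max\{0,\ \tilde\psi-t-C_3m\},\ \cC\big)
\]
is an $L$-system of caps with $L=\xi^{-3}$, and that its zero set contains $\{\psi_j\leq t\}$.

Since $\eta\geq i^{-3}$ and $q_n$ grows exponentially, for large $i$ we have $L\leq q_i^{1/10}$ and $10\sum_{n\geq i}q_n^{-1/2}\leq\min\{m,1/L\}$. We can therefore apply Lemma \ref{lem_cut} at consecutive active times, lowering $\beta$ from $C\xi$ to $0$. This takes finitely many times because $\sum g_n=\infty$. These times contribute at most $100C\xi+\eta$ to the sum in \eqref{eq_cost}.

The resulting set lies in $\{\psi_j\leq t+(C_3+1)m,\ \ell\leq0\}$. At its points in the support of a bump of class $j+1$ we have $l\leq-\Lambda_2\xi^2$, so $\psi_{j+1}<0$ by \eqref{eq_sandwich}. At its other points $\psi_{j+1}=\psi_j$. This proves the claim.

After all the classes we reach $\{\psi_{n_0}\leq Cs^4\eta^2\}$. A point of $Z$ in this set either satisfies $\psi<-s^3\eta^2$, or lies in $\Gamma$, where $\psi_{n_0}\geq\psi+s^3\eta^2$. The lemma follows.
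\end{proof}

\begin{lemma}\label{lem_family}
Let $\rho_0$ and $\kappa\geq0$ be smooth invariant psh functions, with $\rho_0$ strictly psh. Let $t<t'$ and $\tau_1>0$. Assume that $\{\rho_0\leq t'\}$ is compact and that $\rho_0+\tau_1\kappa<t$ on the core. Assume also that, for $0\leq\tau\leq\tau_1$, every point with $t\leq\rho_0+\tau\kappa\leq t'$ and $\kappa>0$ is regular and is not critical for $\rho_0+\tau\kappa$. Then, for every large $i$, the set $\{\rho_0+\tau_1\kappa\leq t'\}$ dominates $\{\rho_0\leq t\}$ between time $i$ and some later time.
\end{lemma}

\begin{proof}
Let $e=(t'-t)/(8\tau_1)$ and $Z=\{\kappa\geq e\}$, and let $\kappa_1>0$ be an upper bound for $\kappa$ on $\{\rho_0\leq t'\}$. Let $u$ range over the middle half of $[t,t']$. By compactness, Lemma \ref{lem_bump} applies with $\eta=1$ and with uniform constants to all the functions $\rho_0+\tau\kappa-u$. For $0\leq\tau'-\tau\leq s^3/\kappa_1$, it shows that $\{\rho_0+\tau\kappa\leq u\}$ is dominated by
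\[
 \{\rho_0+\tau'\kappa\leq u+Cs^4+e(\tau'-\tau)\}.
\]
Start from $u=(t+t')/2$ and go from $\tau=0$ to $\tau=\tau_1$ in $O(s^{-3})$ steps. The total increase of $u$ is $e\tau_1+O(s)$, which is less than $(t'-t)/4$ for small $s$.
\end{proof}

\section{Proof of the inductive proposition}\label{sec_ind}

\subsection{Choice of a defining function}

Caps can only be removed at regular points. We therefore need a way of making the domain thin near a toral chart without moving its boundary at the points which are not regular.

The fixed spaces in $\R^D$ of the maps $S_t$, $t\neq0$, are finitely many proper subspaces. Let $I_0$ be the product of the squared distances to them. Let $I_1,\dots,I_k$ generate the algebra of real $S$-invariant polynomials, and put
\[
 I=(I_0,\,I_0I_1,\dots,I_0I_k),\qquad\kappa=|\Im I|^2 .
\]
The map $I$ has rank $d-1$ on $M\setminus\Sigma$. Indeed $I_0>0$ there, and invariant polynomials are $C^1$-dense among invariant smooth functions. The function $\kappa$ is invariant and psh. It vanishes at every point $p$ which is not regular, since $I(p)=0$ if $p$ has a non trivial stabilizer, and $I(p)$ is real if $S_tp=\sigma p$.

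\begin{lemma}\label{lem_kappa}
If $r_*$ is small enough, then for every $\tau\geq0$ the function $\rho+\tau\kappa$ has no critical point in $M_{r_*}\setminus M$.
\end{lemma}

\begin{proof}
We follow an argument of Milnor \cite[\S3]{Mi}. Near $M$, the function $\rho$ has no critical point outside $M$. So the critical points in question lie in the semianalytic set where $\rho>0$ and $d\kappa$ is a negative multiple of $d\rho$. Suppose that this set accumulates on $M$. By the curve selection lemma it contains an analytic arc issuing from a point of $M$. Along this arc $\rho$ and $\kappa$ are analytic, nonnegative, and zero at the origin. Hence $\rho'>0$ and $\kappa'\geq0$ near the origin, which is a contradiction.
\end{proof}

Now fix the data of Proposition \ref{prop_ind}, and radii $r<r_1<r_2<r'$. Write $w=(\varphi,x)$ in the toral chart.

If $p\in M$ has components $p_k$ of weight $k$, then $\rho(S_{iv}p)=\sum_k|p_k|^2\sinh^2(2\pi kv)$. For $p\notin\Sigma$ this is a strictly convex function of $v$ which vanishes only at $0$. Hence the arcs $\{S_{iv}p\;|\;\rho\leq r'^2\}$ are compact and pairwise disjoint. The formula $\iota(\theta+iv,w)=S_{iv}\iota(\theta,w)$ therefore extends our coordinates to a neighbourhood of all the arcs through real points with $|x|\leq1.2\,b$. In this neighbourhood $I$ is an immersion in $w$ which is real for real $w$. So $\kappa$ is comparable to $|\Im w|^2$, and its Levi form is at least $c|dw|^2$.

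Let $\chi=\chi(\Re x)\in[0,1]$ be a cut-off function, equal to $1$ for $|\Re x|\leq b$ and to $0$ for $|\Re x|\geq1.1\,b$. Put $\Psi=\rho+\tau_1\kappa$. We fix $\tau_1$ so large that the following properties hold for all $\lambda\in[0,1]$.
\begin{itemize}
\item[a)] $\chi$ extends by zero to a smooth invariant function on $\{\Psi<r'^2\}$. Indeed, in our coordinates $|\Im w|=O(\tau_1^{-1/2})$ on this set.
\item[b)] $\Psi+\lambda\chi$ is uniformly strictly psh, since the Levi form of $\chi$ is at least $-C|dw|^2$.
\item[c)] On the support of $\chi$, the three quantities
\[
 |d(\Psi+\lambda\chi)(p)|,\qquad\min_{t\in\T}\dist(S_tp,\sigma p),\qquad\sqrt{\Psi(p)}
\]
are at least a constant times $|\Im\theta|+|\Im w|$. The last one is also at most a constant times this sum.
\end{itemize}
Only the first bound in c) needs an argument. Let $Y$ be the Euler field in the variables $(\Im\theta,\Im w)$. Then $Y\chi=0$ and $Y\kappa\geq c|\Im w|^2$. The convexity noted above gives
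\[
 Y\rho\geq c|\Im\theta|^2-C|\Im w|\,(|\Im\theta|+|\Im w|).
\]
So $Y(\Psi+\lambda\chi)\geq c(|\Im\theta|^2+|\Im w|^2)$ for large $\tau_1$, as required.

By c) there is $C_1$ such that, for every $\eta>0$,
\begin{equation}\label{eq_thin}
 |\Im\theta|+|\Im w|\leq C_1\eta\qquad\text{whenever }|\Re x|\leq b\text{ and }\Psi\leq2\eta^2 .
\end{equation}
Put $\Lambda_0=16(2\pi C_1+1)/b^2$. Fix $C_0\geq1$ so large that
\begin{equation}\label{eq_C0}
 C_0\geq2(\Lambda_0b^2+2\pi C_1),\qquad C_1/C_0\leq b/10,\qquad r_2^2+2C_0^{-2}<r'^2 .
\end{equation}

\begin{lemma}\label{lem_stop}
For every large $i$ there are an active time $n\geq i$ and $\lambda\in[0,r_2^2]$ such that, with $\eta=g_n/C_0$, the set $\{\Psi+\lambda\chi\leq\lambda+\eta^2\}$ dominates $M_r$ between times $i$ and $n$.
\end{lemma}

\begin{proof}
By Lemmas \ref{lem_family} and \ref{lem_kappa}, the set $\{\Psi\leq r_1^2\}$ dominates $M_r$ between time $i$ and some active time $i_0$. We continue with sets
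\[
 K_j=\{\Psi+\lambda_j\chi\leq t_j\},\qquad\eta_j^2:=t_j-\lambda_j,
\]
reached at active times $i_j$, starting from $\lambda_0=0$ and $t_0=r_1^2$.

Suppose that $g_{i_j}\leq C_0\eta_j$. Then $\eta_j\geq i_j^{-3}$, because $i_j$ is active and large. Let $\psi=\Psi+\lambda_j\chi-t_j$. We have $\psi\leq\Psi-\eta_j^2$, so $\Psi\geq\eta_j^2/2$ wherever $|\psi|\leq\eta_j^2/2$. By a), b) and c), Lemma \ref{lem_bump} applies to $\psi$ with $\eta=\eta_j$ and $Z=\operatorname{supp}\chi$, and its constants do not depend on $j$. It shows that $K_{j+1}$ dominates $K_j$, where
\[
 \lambda_{j+1}=\lambda_j+s^3\eta_j^2,\qquad t_{j+1}=t_j+Cs^4\eta_j^2 .
\]
For a fixed small $s$ we have $\eta_{j+1}^2\leq(1-s^3/2)\eta_j^2$. So the total increase of $t_j$ is at most $2Cs$, and $t_j$ stays below $r_2^2$.

Suppose that $g_n\leq C_0\eta_j$ for all $j$ and all $n\in[i_j,i_{j+1})$. Then the process would never stop, and \eqref{eq_cost} would give
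\[
 \sum_{n\geq i_0}g_n\leq C_0\,C\sum_j\eta_j<\infty .
\]
This contradicts \eqref{eq_arith}. Hence we reach some $K_j$ for which there is $n\geq i_j$ with $g_n>C_0\eta_j$. We take this $n$, and $\lambda=\lambda_j$.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Proposition \ref{prop_ind}]
Take $i$ large and let $n,\lambda,\eta$ be given by Lemma \ref{lem_stop}. Put
\[
 q=q_n,\qquad Q=q_{n+1},\qquad T=\Lambda_0q\eta,\qquad\psi=\Psi+\lambda\chi-\lambda-\eta^2 .
\]
Since $\eta\geq1/(C_0n^2)$, both $q$ and $T$ tend to infinity with $i$. We will produce an $\eps_n$-perturbation on $\{\psi\leq0\}$ by gluing.

By \eqref{eq_C0}, the set $D=\{\psi<\eta^2\}$ is relatively compact in $\{\Psi<r'^2\}\subset M_{r'}$. Cover it by
\[
 U=D\setminus\{|\Re x|\leq0.4\,b\},\qquad V=D\cap\{|\Re x|<0.6\,b\}.
\]
These are the sets of Lemma \ref{lem_glue}, with $\eta^2$ in the role of $\delta$, for the function $\vartheta=\eta^2\max\{-1,\,5-10|\Re x|/b\}$ extended by $-\eta^2$ outside the chart.

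Let $h$ be the twist \eqref{eq_twist}. By \eqref{eq_thin}, \eqref{eq_C0} and the choice of $\Lambda_0$,
\[
 |A(x)|\,e^{2\pi q|\Im\theta|}\leq\begin{cases}Q^{1/2}&\text{on }V,\\ e^{-q\eta}&\text{on }U\cap V.\end{cases}
\]
Thus $hS_\alpha h^{-1}$ is $CQ^{-1/2}$-close to $S_\alpha$ on $V$. Moreover, $h$ is the flow of a constant multiple of $q^{-1}A(x)\sin(2\pi q\theta)\,dx_1\wedge\dots\wedge dx_{d-2}$, and this form has size at most $Ce^{-q\eta}$ on $U\cap V$.

We cannot conjugate $F$ by $h$ directly, because $h^{-1}(V)$ leaves the chart. In the model space, consider the function
\[
 \rho_0=|\Im\theta|^2+Q^{-2}|\Im\varphi|^2+|x|^2 .
\]
Then $h^{-1}(V)\subset\{\rho_0\leq b^2/2\}$. As core we take $\{\varrho\leq b^2/2\}$, which contains the closure of $V$ in its interior. Lemma \ref{lem_family} applies to $\rho_0$, with $|\Im\varphi|^2$ in the role of $\kappa$ and with $\tau_1=1$. It shows that $\{\varrho\leq2b^2\}$ dominates $\{\rho_0\leq b^2\}$ between times $j$ and $k$, where $j$ can be taken as large as we wish once $h$ is fixed.

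Choose $\delta\leq e^{-\sqrt q}$ so small that every $\delta$-perturbation $F$ on $M_{r'}$, read in the chart, is an $\eps_k$-perturbation on $\{\varrho\leq2b^2\}$. We obtain an $\eps_j$-perturbation $F'$ on $\{\rho_0\leq b^2\}$, and a map $G'$ with $F'G'=G'F$ near $V$. This map is the flow of a real deformation whose size tends to zero as $j\to\infty$. For large $j$, the data
\[
 F_U=F,\qquad F_V=hF'h^{-1},\qquad c=hG'
\]
satisfy the hypotheses of Lemma \ref{lem_glue}, with $P=q$ and with smallness $e^{-\sqrt q}$. The lemma gives an $\eps_n$-perturbation $f_1$ on $\{\psi\leq0\}$.

Define $G_1$ on $M$ to be $G_VhG'$ on $\{|x|\leq b/2\}$ and $G_U$ elsewhere. The two formulas agree near $\{|x|=b/2\}$, so $G_1\in\Diff$. The identity $f_1G_1=G_1F$ holds on an open subset of $M$, and hence on all of $M$ by analyticity. If $i$ and then $j$ are large, $G_1$ is $\eps/2$-close to $h_{q,T}$. Its Lipschitz constant is bounded in terms of $h$ alone.

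Finally, Lemma \ref{lem_stop} conjugates $f_1$ to an $\eps_i$-perturbation on $M_r$. The conjugacy $G_0\in\Diff$ is $C^1$-close to the identity. For $i$ large enough, $G=G_0G_1$ satisfies i) and ii).
\end{proof}

\section{Proofs of Theorems \ref{thmB} and \ref{thmC}}\label{sec_last}

\begin{proof}[Proof of Theorem \ref{thmB}]
Theorem \ref{thmA} gives i) $\Rightarrow$ ii), and ii) $\Rightarrow$ iii) is clear. For the last implication we use the following theorem \cite[Theorem 3.1]{Ra}, see also \cite{Ru}. Consider a formally linearizable germ of biholomorphism of $(\C^d,0)$, whose linear part is diagonalizable with eigenvalues $\lambda_1,\dots,\lambda_d$. Let $\Omega(J)$ be the least nonzero value of $|\lambda^m-\lambda_i|$ over all $i$ and all multi-indices with $2\leq|m|\leq J$. If $\sum_j2^{-j}\log(1/\Omega(2^{j+1}))<\infty$, then the germ is holomorphically linearizable.

Let $\alpha$ be a Brjuno number, and let an analytic map $f$ be the $C^\infty$ limit of $f_k=H_kS_\alpha H_k^{-1}$. Let $p$ be fixed by $S$. Along a subsequence, $H_k(p)$ converges to a fixed point $p_\infty$ of $f$.

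For each $j$, the action of $f_k$ on the $j$-jets of functions at $H_k(p)$ is conjugate to the action of $S_\alpha$ on the $j$-jets at $p$. The latter belongs to a representation of $\T$. So all these operators are annihilated by one polynomial with simple roots, which lie in $e^{2\pi i\alpha\Z}$. This passes to the limit. Hence $f$ acts diagonalizably on the jets of every order at $p_\infty$. Lifting eigenvectors from one order to the next gives a formal linearization of $f$.

The eigenvalues of $Df(p_\infty)$ are integer powers of $e^{2\pi i\alpha}$. Therefore $\Omega(J)\geq\min_{0<k\leq CJ}\dist(k\alpha,\Z)$, and the series above converges because $\alpha$ is a Brjuno number. So $f$ is holomorphically conjugate near $p_\infty$ to a diagonal unitary map. The small invariant polydiscs intersect $M$ in arbitrarily small invariant neighbourhoods of $p_\infty$. Thus $f$ is not topologically transitive.
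\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Here $M_\C$ can be taken to be the whole quadric $\{\sum z_j^2=1\}\subset\C^{2m}$. The real part of a point of the quadric is never zero, and $S$ acts freely on $\R^{2m}\setminus\{0\}$. So every point outside $M$ is regular. Moreover, $\rho$ has no critical points outside $M$.

Given $R$ large and $r$ small, apply Lemma \ref{lem_family} with
\[
 \rho_0=\rho,\qquad\kappa=1,\qquad t=R^2,\qquad t'=R^2+r^2/2,\qquad\tau_1=R^2-r^2/2 .
\]
It shows that $M_r$ dominates $M_R$, starting from any large time. Insert this as an initial step in the proof of Theorem \ref{thmA}. That proof then gives its conclusion on $M_{R-1}$. The inverse maps are defined, converge, and are close to $S_{-\alpha}$ on $M_{R-2}$.

Take $R>\Delta+3$. By Cartan's extension theorem and the open mapping theorem, a bounded holomorphic function on $M_\C\cap\{|z|<\Delta+1\}$ extends to the ball of radius $\Delta$, with its norm multiplied by at most a fixed constant. We apply this to the coordinates of $f-S_\alpha$ and of $f-f_j$, and to the corresponding differences of inverses. This gives the theorem.
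\end{proof}

\end{document}
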